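\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\sss}{\mathbb S}
\newcommand{\cc}{\mathcal C}
\newcommand{\el}{\mathcal L}
\newcommand{\dd}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent\emph{Proof. }}
\newcommand{\cvd}{\hfill$\square$\bigskip}

\begin{document}

\title{A sharp Alexandrov--Fenchel inequality for non-convex domains in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract:} We study compact domains of $\rr^{n+1}$ with $(n-1)$-convex boundary. We prove that, if the first Betti number vanishes, the sharp Alexandrov--Fenchel inequality between the total mean curvatures of order $n-1$ and $n-2$ holds, with equality only for balls. The dimension is arbitrary, and the domain need not be star-shaped, outward minimizing or embedded. The deficit controls the distance of the convex hull from a ball, with a constant independent of the dimension. Finally we extend the inequality to mixed volumes with smooth convex reference bodies.}

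\section{Introduction}

The Alexandrov--Fenchel inequalities compare the curvature integrals of a convex body. A long-standing problem asks whether convexity can be replaced by the positivity of the curvatures which appear in them. Let $\Omega\subset\rr^{n+1}$, $n\geq2$, be a compact domain with smooth boundary $\Sigma$. Let $\sigma_k$ be the $k$-th elementary symmetric function of the principal curvatures, $H_k=\sigma_k/\binom nk$ and $\omega_n=|\sss^n|$. The domain is called \emph{$k$-convex} if $\sigma_1,\dots,\sigma_k\geq0$. For $1\leq k\leq n-1$ it is conjectured that every $k$-convex domain satisfies
\begin{equation}\label{conj}
\left(\frac1{\omega_n}\int_\Sigma H_{k-1}\right)^{\frac1{n-k+1}}\leq\left(\frac1{\omega_n}\int_\Sigma H_k\right)^{\frac1{n-k}}.
\end{equation}

This statement goes back to Trudinger \cite{Tr}, whose argument is incomplete (see \cite{GL}). Guan and Li \cite{GL} proved it for star-shaped domains, using the inverse curvature flows of Gerhardt \cite{Ge} and Urbas \cite{Ur}. For $k=1$, Huisken obtained it for outward minimizing domains from the weak inverse mean curvature flow \cite{HI}; see \cite{FS,AFM}. Dalphin, Henrot, Masnou and Takahashi \cite{DHMT} treated axially symmetric surfaces of $\rr^3$ by a rearrangement of the profile curve, and Glaudo \cite{Gl} studied nearly spherical domains. Optimal transport gives \eqref{conj} for $(k+1)$-convex domains with a non-sharp constant \cite{CW1}, as well as sharp inequalities with the volume on the left-hand side \cite{CW2,Q}.

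We consider the case $k=n-1$ and replace all these geometric assumptions by a topological one. From now on a \emph{domain} is a compact connected $(n+1)$-manifold $\Omega$ with smooth boundary $\Sigma$, together with an immersion $X:\Omega\to\rr^{n+1}$. We denote by $K$ the convex hull of $X(\Omega)$, by $h$ the support function of $K$, and we set
$$
W_1=\frac1{\omega_n}\int_\Sigma H_{n-1},\qquad W_2=\frac1{\omega_n}\int_\Sigma H_{n-2}.
$$
Our main result reads as follows.

\begin{Theorem}\label{main}
Let $n\geq2$ and let $\Omega$ be an $(n-1)$-convex domain with $b_1(\Omega)=0$, for example a simply connected one. Then:
\begin{itemize}
\item[(1)] $W_2\leq W_1^2$, that is, \eqref{conj} holds for $k=n-1$;
\item[(2)] there is a ball $B$ of radius $W_1$ whose support function $h_B$ satisfies
$$
W_1^2-W_2\geq\frac19\left(\frac1{\omega_n}\int_{\sss^n}|h-h_B|\right)^2;
$$
\item[(3)] $W_2=W_1^2$ if and only if $X$ is a diffeomorphism onto a round ball.
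\end{itemize}
\end{Theorem}

Part (1) is a special case of an inequality for mixed volumes. Fix smooth convex bodies $\cc=(C_1,\dots,C_{n-1})$ with positive curvature, and write $V(L,M)=V(L,M,C_1,\dots,C_{n-1})$ for convex bodies $L,M$. In Section \ref{prel} we define a mixed curvature $H_\cc$ of $\Sigma$, equal to $H_{n-1}$ when every $C_i$ is the unit ball. If $\nu$ is the outward unit normal, we put
\begin{equation}\label{mixed}
V(\Omega,L)=\frac1{n+1}\int_\Sigma h_L(\nu)H_\cc,\qquad
V(\Omega,\Omega)=\frac1{n+1}\int_\Sigma\langle X,\nu\rangle H_\cc.
\end{equation}
For convex $\Omega$ these are the usual mixed volumes.

\begin{Theorem}\label{main2}
Let $\Omega$ be a domain such that $H_\cc\geq0$ and, at every point of $\Sigma$, at most one principal curvature is negative. Let $b=b_1(\Omega)$. Then, for every convex body $L$,
\begin{equation}\label{AFb}
\big(V(\Omega,L)+b\,V(K,L)\big)^2\geq\big(V(\Omega,\Omega)+b\,V(K,K)\big)\,V(L,L).
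\end{equation}
In particular, if $b=0$, then $V(\Omega,L)^2\geq V(\Omega,\Omega)\,V(L,L)$.
\end{Theorem}

The main difficulty is that the Gauss map of $\Sigma$ is not injective, so the support function has several branches. We add them, each with the sign of the Gauss--Kronecker curvature, and obtain a single function $\Psi$ on the sphere. It need not be the support function of a convex body, but it has two useful properties. First, it solves a \emph{linear} elliptic equation, the Christoffel equation, whose datum is the push-forward of $H_{n-1}\,dA$ by the Gauss map. Second, it lies above \emph{every} branch when $b_1(\Omega)=0$. Together they reduce Theorem \ref{main} to the Poincar\'e inequality on the sphere.

Several ingredients are classical. Extensions of the support function to non-convex sets by means of the Euler characteristic appear in the works of Groemer \cite{Gr} and Br\"ocker \cite{Bro}, and multivalued support functions in \cite{LLR}. For surfaces of revolution, passing to $\Psi$ is close to the rearrangement in \cite{DHMT}. The use of Morse theory for partially convex domains goes back to Sha \cite{Sh} and Wu \cite{Wu}. The spectral approach to the convex case is due to Hurwitz, Hilbert and Alexandrov; see \cite{Sc,GMTZ}. Our contribution is to compare the curvature integrals of $\Omega$ with those of $\Psi$.

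We do not prove the whole conjecture. The cases $k<n-1$ are not treated, and for $b_1(\Omega)>0$ we obtain \eqref{AFb} instead of \eqref{conj}.

The paper is divided in the following way. Section \ref{prel} contains the notation and the known results that we need. In Section \ref{signed} we define $\Psi$ and compute its equation, and in Section \ref{lower} we bound it from below. Section \ref{ineq} proves the inequalities, and Section \ref{stab} proves the stability estimate and the equality case. The last section discusses the topological hypothesis.

\section{Preliminaries}\label{prel}

\subsection{Curvatures}
We identify $T_p\Sigma$ with $\nu(p)^\perp=T_{\nu(p)}\sss^n$ through $dX$. The shape operator is $A=d\nu$, so $A=I$ on the unit sphere and $\sigma_n=\det A$. We write $u=\langle X,\nu\rangle$. By the definition of $h$,
\begin{equation}\label{uh}
u\leq h(\nu)\quad\text{on }\Sigma.
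\end{equation}

\begin{Lemma}\label{descartes}
If $\kappa\in\rr^m$ satisfies $\sigma_1(\kappa),\dots,\sigma_{m-1}(\kappa)\geq0$, then at most one entry of $\kappa$ is negative.
\end{Lemma}
\proof The coefficients of $\prod_i(t+\kappa_i)=\sum_j\sigma_j(\kappa)t^{m-j}$ change sign at most once. By Descartes' rule this polynomial has at most one positive root, counted with multiplicity.
\cvd

Let $D(M_1,\dots,M_n)$ be the mixed discriminant, that is, the symmetric multilinear function of $n$ endomorphisms with $D(M,\dots,M)=\det M$. We have
\begin{equation}\label{discr}
D(M_1A,\dots,M_nA)=\det A\;D(M_1,\dots,M_n).
\end{equation}
Moreover $H_k=D(A,\dots,A,I,\dots,I)$, where $A$ is repeated $k$ times.

We call a smooth map $Z:\Sigma\to\rr^{n+1}$ \emph{tangential} if $\langle dZ,\nu\rangle=0$. In this case $dZ$ is an endomorphism of $T\Sigma$. Both $X$ and $\nu$ are tangential. The next lemma is the usual symmetry of mixed volumes, whose proof does not need convexity.

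\begin{Lemma}\label{sym}
If $Z_0,\dots,Z_n$ are tangential, then
$$
\int_\Sigma\langle Z_0,\nu\rangle D(dZ_1,dZ_2,\dots,dZ_n)=\int_\Sigma\langle Z_1,\nu\rangle D(dZ_0,dZ_2,\dots,dZ_n).
$$
\end{Lemma}
\proof For $\rr^{n+1}$-valued forms $\alpha_0,\dots,\alpha_n$ put
$$
\det(\alpha_0,\dots,\alpha_n)=\sum_\pi\operatorname{sgn}(\pi)\,\alpha_0^{\pi(0)}\wedge\dots\wedge\alpha_n^{\pi(n)}.
$$
The differential of the $(n-1)$-form $\det(Z_0,Z_1,dZ_2,\dots,dZ_n)$ is
$$
\det(Z_0,dZ_1,dZ_2,\dots,dZ_n)-\det(Z_1,dZ_0,dZ_2,\dots,dZ_n).
$$
Since the $dZ_i$ take values in $\nu^\perp$, the first term equals
$$
n!\,\langle Z_0,\nu\rangle D(dZ_1,\dots,dZ_n)\,dA,
$$
and similarly for the second. We conclude by Stokes' theorem.
\cvd

Taking two of the maps equal to $X$ and the others equal to $\nu$, we recover the Minkowski formula
\begin{equation}\label{mink}
\int_\Sigma H_{n-2}=\int_\Sigma uH_{n-1}.
\end{equation}

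\subsection{Mixed volumes}
We refer to \cite{Sc} for the facts on convex bodies recalled here. For $\varphi\in C^\infty(\sss^n)$ let $r[\varphi]=\nabla^2\varphi+\varphi I$. The map
$$
Y_\varphi=(\nabla\varphi)(\nu)+\varphi(\nu)\nu:\Sigma\to\rr^{n+1}
$$
is tangential, with $\langle Y_\varphi,\nu\rangle=\varphi(\nu)$ and $dY_\varphi=r[\varphi]A$, where $r[\varphi]$ is evaluated at $\nu$. Let $c_i$ be the support function of $C_i$. We define
\begin{align*}
H_\cc&=D(I,r[c_1]A,\dots,r[c_{n-1}]A)&&\text{on }\Sigma,\\
\el\varphi&=D(r[\varphi],r[c_1],\dots,r[c_{n-1}])&&\text{on }\sss^n.
\end{align*}
The operator $\el$ is elliptic, because each $r[c_i]$ is positive definite. It is formally self-adjoint by Lemma \ref{sym} applied to the unit sphere. If all the $C_i$ are unit balls, then $H_\cc=H_{n-1}$ and $\el=1+\frac1n\Delta$.

For any convex body $M$ the distribution $\el h_M$ is a non-negative measure, the mixed area measure of $M,C_1,\dots,C_{n-1}$, and
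$$
(n+1)V(L,M)=\int_{\sss^n}h_L\,\el h_M.
$$
We use the classical Alexandrov--Fenchel inequality $V(L,M)^2\geq V(L,L)V(M,M)$ in the following form. If $L$ is smooth with positive curvature, then
\begin{equation}\label{AF}
\left(\int_{\sss^n}h_L\,\el\varphi\right)^2\geq\int_{\sss^n}\varphi\,\el\varphi\int_{\sss^n}h_L\,\el h_L\qquad\text{for all }\varphi\in C^\infty(\sss^n).
\end{equation}
Indeed the difference of the two sides does not change when we replace $\varphi$ by $\varphi+th_L$, which is a support function for large $t$.

We regularize with the semigroup $P_\eps=e^{\eps\el}$, $\eps>0$. It has a smooth, positive and symmetric kernel, and it commutes with $\el$. As $\eps\to0$, we have $P_\eps\varphi\to\varphi$ uniformly if $\varphi$ is continuous, and in $L^1$ if $\varphi$ is integrable.

\subsection{Morse theory on manifolds with boundary}
We need the following standard result \cite{Bra}. Let $f$ be a smooth function without critical points on a compact manifold $\Omega$, and suppose that $f|_{\partial\Omega}$ is a Morse function. Then the homotopy type of $\{f\leq t\}$ changes only at the critical values of $f|_{\partial\Omega}$. At such a value, one cell of dimension $j$ is attached for each critical point of index $j$ at which $\nabla f$ points inwards. The critical points at which $\nabla f$ points outwards give no contribution.

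\section{The signed support function}\label{signed}

Let $v\in\sss^n$ be a regular value of the Gauss map. Then $\nu^{-1}(v)$ is finite and $\sigma_n\neq0$ on it. We define
\begin{equation}\label{Psi}
\Psi(v)=\sum_{p\in\nu^{-1}(v)}\operatorname{sgn}\sigma_n(p)\;u(p).
\end{equation}
By Sard's theorem $\Psi$ is defined almost everywhere. By the area formula $\int_{\sss^n}|\Psi|\leq\int_\Sigma|u\,\sigma_n|<\infty$, and for every continuous function $\psi$
\begin{equation}\label{area}
\int_{\sss^n}\Psi\psi=\int_\Sigma u\,\sigma_n\,\psi(\nu).
\end{equation}
Let $\mu$ be the finite measure on $\sss^n$ given by $\int\psi\,d\mu=\int_\Sigma\psi(\nu)H_\cc$. It is non-negative if $H_\cc\geq0$.

\begin{Proposition}\label{equation}
For every domain, $\el\Psi=\mu$ in the sense of distributions.
\end{Proposition}
\proof Let $\varphi\in C^\infty(\sss^n)$. Using in order \eqref{area}, \eqref{discr} and Lemma \ref{sym}, we get
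\begin{align*}
\int_{\sss^n}\Psi\,\el\varphi&=\int_\Sigma u\,\det A\;D(r[\varphi],r[c_1],\dots,r[c_{n-1}])\\
&=\int_\Sigma\langle X,\nu\rangle\,D(dY_\varphi,dY_{c_1},\dots,dY_{c_{n-1}})\\
&=\int_\Sigma\langle Y_\varphi,\nu\rangle\,D(dX,dY_{c_1},\dots,dY_{c_{n-1}})=\int_\Sigma\varphi(\nu)H_\cc.
\end{align*}
\cvd

\section{The lower estimate}\label{lower}

This is the only step of the proof of the inequalities in which the topology of $\Omega$ enters.

\begin{Proposition}\label{above}
Suppose that at every point of $\Sigma$ at most one principal curvature is negative, and let $b=b_1(\Omega)$. Then $\Omega$ is homotopy equivalent to a graph, and
$$
\Psi\geq(1-b)\,h\qquad\text{almost everywhere on }\sss^n.
$$
\end{Proposition}
\proof For almost every $v$, both $v$ and $-v$ are regular values of $\nu$. Fix such a $v$ and consider
$$
f=-\langle X,v\rangle,\qquad\Omega_t=\{\langle X,v\rangle\geq t\}=\{f\leq-t\}.
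$$
Since $X$ is an immersion of codimension zero, $f$ has no critical points. The critical points of $f|_\Sigma$ are those where $\nu=\pm v$, and there the Hessian is $\pm A$. Hence $f|_\Sigma$ is a Morse function. The gradient of $f$ points inwards exactly at the critical points with $\nu=v$. At such a point $p$ we have $\langle X,v\rangle=u(p)$, and the index is the number of negative principal curvatures. So the index is $0$ if $\sigma_n(p)>0$, and it is $1$ if $\sigma_n(p)<0$.

Therefore, as $t$ decreases, $\Omega_t$ changes only by the attachment of cells of dimension $0$ and $1$. This proves the first claim, and gives $\chi(\Omega)=1-b$. Moreover, for every regular level $t$,
\begin{equation}\label{chi}
\chi(\Omega_t)=\sum_{\nu(p)=v,\ u(p)>t}\operatorname{sgn}\sigma_n(p).
\end{equation}
The first Betti number cannot decrease when a cell of dimension $0$ or $1$ is attached, so $b_1(\Omega_t)\leq b$. If $t<h(v)$, then $\Omega_t$ is not empty, and consequently
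\begin{equation}\label{chi2}
\chi(\Omega_t)=b_0(\Omega_t)-b_1(\Omega_t)\geq1-b.
\end{equation}

Choose $t_0<\min_\Omega\langle X,v\rangle$. For $t=t_0$ the sum in \eqref{chi} runs over the whole of $\nu^{-1}(v)$ and equals $1-b$. Integrating \eqref{chi} over $[t_0,h(v)]$ and using \eqref{chi2}, we find
$$
\Psi(v)-(1-b)t_0=\int_{t_0}^{h(v)}\chi(\Omega_t)\,dt\geq(1-b)\big(h(v)-t_0\big).
$$
\cvd

\section{Proof of the inequalities}\label{ineq}

\noindent\emph{Proof of Theorem \ref{main2}.} Both sides of \eqref{AFb} are continuous in $L$, so we can suppose that $L$ is smooth with positive curvature. Let $\Phi=\Psi+bh$. By Propositions \ref{above} and \ref{equation},
$$
\Phi\geq h,\qquad\el\Phi=\lambda:=\mu+b\,\el h\geq0.
$$
Put $\Phi_\eps=P_\eps\Phi$ and $h_\eps=P_\eps h$. These functions are smooth, and $\Phi_\eps\geq h_\eps$, $\el\Phi_\eps=P_\eps\lambda\geq0$. Hence
\begin{equation}\label{key}
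\int_{\sss^n}\Phi_\eps\,\el\Phi_\eps\geq\int_{\sss^n}h_\eps\,\el\Phi_\eps=\int_{\sss^n}P_{2\eps}h\,d\lambda\longrightarrow\int_{\sss^n}h\,d\lambda
\end{equation}
as $\eps\to0$. In the same way
$$
\int_{\sss^n}h_L\,\el\Phi_\eps=\int_{\sss^n}P_\eps h_L\,d\lambda\longrightarrow\int_{\sss^n}h_L\,d\lambda.
$$
Applying \eqref{AF} to $\Phi_\eps$ and passing to the limit, we obtain
\begin{equation}\label{limit}
\left(\int_{\sss^n}h_L\,d\lambda\right)^2\geq(n+1)V(L,L)\int_{\sss^n}h\,d\lambda.
\end{equation}
By \eqref{mixed}, the integral on the left is $(n+1)\big(V(\Omega,L)+bV(K,L)\big)$. By \eqref{uh} and $H_\cc\geq0$,
$$
\int_{\sss^n}h\,d\lambda=\int_\Sigma h(\nu)H_\cc+(n+1)\,b\,V(K,K)\geq(n+1)\big(V(\Omega,\Omega)+bV(K,K)\big).
$$
This proves \eqref{AFb}.
\cvd

\noindent\emph{Proof of part (1) of Theorem \ref{main}.} Let $L$ and all the $C_i$ be the unit ball. By Lemma \ref{descartes} the hypotheses of Theorem \ref{main2} hold, with $b=0$. Combining \eqref{mink}, \eqref{uh} and \eqref{limit}, we have
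\begin{equation}\label{chain}
W_2=\frac1{\omega_n}\int_\Sigma uH_{n-1}\leq\frac1{\omega_n}\int_\Sigma h(\nu)H_{n-1}\leq W_1^2.
\end{equation}
\cvd

The same argument gives the anisotropic inequality. Let $C$ be a smooth convex body with positive curvature and support function $F>0$. Denote by $H_k^F$ the normalized symmetric functions of the eigenvalues of $r[F]A$.

\begin{Corollary}
If $b_1(\Omega)=0$ and $H_1^F,\dots,H_{n-1}^F\geq0$, then
$$
\left(\int_\Sigma F(\nu)H^F_{n-1}\right)^2\geq(n+1)\,|C|\int_\Sigma F(\nu)H^F_{n-2}.
$$
\end{Corollary}
\proof The endomorphism $r[F]A$ is similar to $r[F]^{1/2}A\,r[F]^{1/2}$. So it has real eigenvalues, and as many negative ones as $A$. By Lemma \ref{descartes} we can apply Theorem \ref{main2} with $L=C_1=\dots=C_{n-1}=C$, for which $H_\cc=H^F_{n-1}$. Finally, Lemma \ref{sym} gives $\int_\Sigma uH^F_{n-1}=\int_\Sigma F(\nu)H^F_{n-2}$.
\cvd

\section{Stability and the equality case}\label{stab}

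In this section $\Omega$ is as in Theorem \ref{main} and $\el=1+\frac1n\Delta$. We write $[\varphi]$ for the mean value of $\varphi$ on $\sss^n$, and $\Pi$ for the projection on the spherical harmonics of degree at most one. Consider the symmetric bilinear form
$$
\dd(\varphi,\psi)=[\varphi][\psi]-[\varphi\,\el\psi].
$$
The eigenvalue of $\el$ on the harmonics of degree $j$ is $1-j(j+n-1)/n$. It is $1$ for $j=0$, it is $0$ for $j=1$, and it is less than $-1$ for $j\geq2$. Therefore
\begin{equation}\label{poinc}
\dd(\varphi,\varphi)\geq\big[(\varphi-\Pi\varphi)^2\big]\geq\big[\,|\varphi-\Pi\varphi|\,\big]^2.
\end{equation}

\noindent\emph{Proof of part (2) of Theorem \ref{main}.} After a translation we can suppose that $0\in K$, so that $h\geq0$. Testing Proposition \ref{equation} with $\varphi=1$ and using Proposition \ref{above}, we have $W_1=[\Psi]\geq[h]>0$. By scaling we can assume $W_1=1$. Then $\delta:=1-W_2$ lies in $[0,1]$, and $\Pi\Psi=1+\langle a,v\rangle$ is the support function $h_B$ of a unit ball $B$.

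Let $\Psi_\eps=P_\eps\Psi$ and $h_\eps=P_\eps h$. By \eqref{key} and \eqref{chain},
\begin{equation}\label{meps}
\liminf_{\eps\to0}\,[\Psi_\eps\el\Psi_\eps]\geq\lim_{\eps\to0}\,[h_\eps\el\Psi_\eps]\geq1-\delta.
\end{equation}
Hence $\limsup_{\eps\to0}\dd(\Psi_\eps,\Psi_\eps)\leq\delta$. Since $\Psi_\eps\to\Psi$ in $L^1$, \eqref{poinc} yields
\begin{equation}\label{s1}
\big[\,|\Psi-h_B|\,\big]\leq\sqrt\delta.
\end{equation}
On the other hand $h_\eps\geq0$ and $\el h_\eps\geq0$, so $\dd(h_\eps,h_\eps)\leq[h_\eps]^2$. The Cauchy--Schwarz inequality for $\dd$ gives
$$
[h_\eps\el\Psi_\eps]=[h_\eps][\Psi_\eps]-\dd(h_\eps,\Psi_\eps)\leq[h_\eps]\left([\Psi_\eps]+\sqrt{\dd(\Psi_\eps,\Psi_\eps)}\right).
$$
We let $\eps\to0$ and use \eqref{meps} and $[h]\leq1$. The result is $1-\delta\leq[h]+\sqrt\delta$. Since $\Psi\geq h$,
\begin{equation}\label{s2}
\big[\,|\Psi-h|\,\big]=1-[h]\leq\delta+\sqrt\delta\leq2\sqrt\delta.
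\end{equation}
Adding \eqref{s1} and \eqref{s2}, we get $[\,|h-h_B|\,]\leq3\sqrt\delta$.
\cvd

\noindent\emph{Proof of part (3) of Theorem \ref{main}.} Balls give equality. Conversely, if $W_2=W_1^2$, then $K$ is a ball by part (2). We can suppose that it is the unit ball centered at the origin. Equality holds in \eqref{chain}, so $u=1$ wherever $H_{n-1}>0$.

The set $E=\{p\in\Omega:|X(p)|=1\}$ is closed and not empty. It is contained in $\Sigma$, because $X$ is an open map on the interior of $\Omega$. At a point of $E$ the hypersurface touches the unit sphere from the inside, so $A\geq I$ there. Hence $H_{n-1}>0$ in a neighborhood of this point in $\Sigma$, where we have $1=u\leq|X|\leq1$. Thus $E$ is open in $\Sigma$.

By Proposition \ref{above} and Lefschetz duality, $H_1(\Omega,\Sigma;\mathbb Z_2)\cong H^n(\Omega;\mathbb Z_2)=0$. So $\Sigma$ is connected and $E=\Sigma$. It follows that $X$ is a local diffeomorphism of compact manifolds with boundary from $\Omega$ to the closed unit ball. It is then a covering, and therefore a diffeomorphism.
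\cvd

\section{The role of the topology}

One of the motivations for \eqref{conj} is the symmetrization of solutions of Hessian equations \cite{Ts}, where it is applied to sublevel sets. For entire functions the hypothesis on $b_1$ then holds automatically.

\begin{Corollary}
Let $f\in C^\infty(\rr^{n+1})$ tend to $+\infty$ at infinity and satisfy $\sigma_j(\nabla^2f)>0$ for $1\leq j\leq n$. Then, for every regular value $t$, the boundary of $\{f\leq t\}$ satisfies $W_2\leq W_1^2$.
\end{Corollary}
\proof Suppose that a symmetric matrix of order $n+1$ has $\sigma_1,\dots,\sigma_n>0$. Then the restriction of its quadratic form to any hyperplane has $\sigma_1,\dots,\sigma_{n-1}>0$; see \cite{CNS}. So the components of $\{f\leq t\}$ are $(n-1)$-convex.

Take a ball containing $\{f\leq t\}$, and a regular value $T>t$ such that $\{f\leq T\}$ contains this ball. After a $C^2$-small perturbation supported in $\{t<f<T\}$, the function is Morse in this region and still satisfies the hypothesis. By Lemma \ref{descartes} its critical points have index at most one. Therefore the map $H_1(\{f\leq t\})\to H_1(\{f\leq T\})$ is injective. It factors through the homology of the ball, so $H_1(\{f\leq t\})=0$.

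We apply Theorem \ref{main} to each component and add the inequalities, using that $W_1$ is non-negative on each of them.
\cvd

We end by showing that the estimate $\Psi\geq h$ can fail when $b_1(\Omega)>0$.

\begin{Example}
{\rm Let $\Omega$ be the tube of radius $\eps<1/n$ around the unit circle of $\rr^2\times\{0\}\subset\rr^{n+1}$. Its principal curvatures are $1/\eps$, with multiplicity $n-1$, and $s/(1+\eps s)$, with $s\in[-1,1]$. Hence it is $(n-1)$-convex. If $v'$ is the projection of $v$ on $\rr^2$, the two points with normal $v$ give
$$
\Psi(v)=(|v'|+\eps)-(-|v'|+\eps)=2|v'|,\qquad h(v)=|v'|+\eps.
$$
So $\Psi<h$ on the set $\{|v'|<\eps\}$. This set is symmetric under $v\mapsto-v$, so the estimate cannot be restored by adding a linear function. The tube is not a counterexample to \eqref{conj}, since $W_2=O(\eps)$ while $W_1$ stays bounded away from zero. It shows that our argument needs a further idea for domains with handles.}
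\end{Example}

\begin{thebibliography}{GMTZ}

\bibitem[AFM]{AFM}
\textsc{V. Agostiniani, M. Fogagnolo, L. Mazzieri,} \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. \textbf{244} (2022), 51--85.

\bibitem[Bra]{Bra}
\textsc{D. Braess,} \emph{Morse-Theorie f\"ur berandete Mannigfaltigkeiten}, Math. Ann. \textbf{208} (1974), 133--148.

\bibitem[Bro]{Bro}
\textsc{L. Br\"ocker,} \emph{Euler integration and Euler multiplication}, Adv. Geom. \textbf{5} (2005), 145--169.

\bibitem[CNS]{CNS}
\textsc{L. Caffarelli, L. Nirenberg, J. Spruck,} \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem[CW1]{CW1}
\textsc{S.-Y. A. Chang, Y. Wang,} \emph{Inequalities for quermassintegrals on $k$-convex domains}, Adv. Math. \textbf{248} (2013), 335--377.

\bibitem[CW2]{CW2}
\textsc{S.-Y. A. Chang, Y. Wang,} \emph{Some higher order isoperimetric inequalities via the method of optimal transport}, Int. Math. Res. Not. (2014), 6619--6644.

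\bibitem[DHMT]{DHMT}
\textsc{J. Dalphin, A. Henrot, S. Masnou, T. Takahashi,} \emph{On the minimization of total mean curvature}, J. Geom. Anal. \textbf{26} (2016), 2729--2750.

\bibitem[FS]{FS}
\textsc{A. Freire, F. Schwartz,} \emph{Mass-capacity inequalities for conformally flat manifolds with boundary}, Comm. Partial Differential Equations \textbf{39} (2014), 98--119.

\bibitem[Ge]{Ge}
\textsc{C. Gerhardt,} \emph{Flow of nonconvex hypersurfaces into spheres}, J. Differential Geom. \textbf{32} (1990), 299--314.

\bibitem[Gl]{Gl}
\textsc{F. Glaudo,} \emph{Minkowski inequality for nearly spherical domains}, Adv. Math. \textbf{408} (2022), 108595.

\bibitem[Gr]{Gr}
\textsc{H. Groemer,} \emph{Minkowski addition and mixed volumes}, Geom. Dedicata \textbf{6} (1977), 141--163.

\bibitem[GL]{GL}
\textsc{P. Guan, J. Li,} \emph{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. \textbf{221} (2009), 1725--1732.

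\bibitem[GMTZ]{GMTZ}
\textsc{P. Guan, X.-N. Ma, N. Trudinger, X. Zhu,} \emph{A form of Alexandrov--Fenchel inequality}, Pure Appl. Math. Q. \textbf{6} (2010), 999--1012.

\bibitem[HI]{HI}
\textsc{G. Huisken, T. Ilmanen,} \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem[LLR]{LLR}
\textsc{R. Langevin, G. Levitt, H. Rosenberg,} \emph{H\'erissons et multih\'erissons}, Banach Center Publ. \textbf{20} (1988), 245--253.

\bibitem[Q]{Q}
\textsc{G. Qiu,} \emph{A family of higher-order isoperimetric inequalities}, Commun. Contemp. Math. \textbf{17} (2015), 1450015.

\bibitem[Sc]{Sc}
\textsc{R. Schneider,} \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press (2014).

\bibitem[Sh]{Sh}
\textsc{J.-P. Sha,} \emph{$p$-convex Riemannian manifolds}, Invent. Math. \textbf{83} (1986), 437--447.

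\bibitem[Tr]{Tr}
\textsc{N. S. Trudinger,} \emph{Isoperimetric inequalities for quermassintegrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{11} (1994), 411--425.

\bibitem[Ts]{Ts}
\textsc{K. Tso,} \emph{On symmetrization and Hessian equations}, J. Analyse Math. \textbf{52} (1989), 94--106.

\bibitem[Ur]{Ur}
\textsc{J. I. E. Urbas,} \emph{On the expansion of starshaped hypersurfaces by symmetric functions of their principal curvatures}, Math. Z. \textbf{205} (1990), 355--372.

\bibitem[Wu]{Wu}
\textsc{H. Wu,} \emph{Manifolds of partially positive curvature}, Indiana Univ. Math. J. \textbf{36} (1987), 525--548.

\end{thebibliography}
\end{document}
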